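# The Strauss conjecture in high dimensions on asymptotically Euclidean manifolds and outside convex obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove small-data global existence for semilinear wave equations with power $p_S(n)<p\le \frac{n+3}{n-1}$, where $p_S(n)$ is the Strauss exponent, in every dimension $n\ge4$. The result holds on nontrapping asymptotically Euclidean manifolds and outside strictly convex obstacles. No symmetry is assumed, the metric may be any short-range perturbation or a moderately long-range one, and scattering damping is allowed. On such backgrounds the Strauss exponent had previously been reached only for $n\le4$.

## 1. Introduction

Let $M=\mathbb R^n\setminus\mathcal K$ be connected, where $\mathcal K$ is compact with smooth boundary and may be empty. Let $g$ be a smooth Riemannian metric on $\overline M$. We study real solutions of

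$$
u_{tt}-\Delta_gu+\mu(t)u_t=F_p(u),\qquad u|_{\partial M}=0,\qquad (u,u_t)|_{t=0}=\varepsilon(u_0,u_1), \tag{1.1}
$$

where

$$
F_p\in C^1(\mathbb R),\qquad F_p(0)=0,\qquad |F_p'(u)|\le C|u|^{p-1}. \tag{1.2}
$$

The Strauss exponent $p_S(n)$ is the positive root of $(n-1)p^2-(n+1)p-2=0$.

### Previous results

In Minkowski space, with $\mu=0$ and $F_p=|u|^p$, small solutions can blow up when $1<p\le p_S(n)$; see [J, Si, YZ, Z]. Global existence for $p_S(n)<p\le\frac{n+3}{n-1}$ in all dimensions is due to Georgiev, Lindblad and Sogge [GLS]; see also Tataru [T].

On other backgrounds, existence down to $p_S(n)$ is known in low dimensions:

- outside nontrapping obstacles for $n=4$ [DMSZ], $n=3,4$ [HMSSZ] and $n=2$ [SSW];
- on asymptotically Euclidean manifolds and asymptotically flat space-times for $n=3,4$, with the nonradial part of the metric short range [SW, WY, LMSTW, MW];
- with time-integrable damping on nontrapping asymptotically Euclidean manifolds for $n=3,4$, by Liu and Wang [LW1], which is the starting point of this paper;
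- with space-dependent scattering damping on $\mathbb R^3$ [AMW].

For $n\ge5$, global Strichartz estimates give existence at the conformal power $\frac{n+3}{n-1}$. To my knowledge, existence down to $p_S(n)$ for general data was not known for any $n\ge5$, even outside a ball or for a small compactly supported perturbation of the metric.

### The new result

Assume that, for all multi-indices $\kappa$,

$$
|\partial^\kappa(g_{ik}-\delta_{ik})|\le C_\kappa\langle x\rangle^{-\rho-|\kappa|},\qquad \rho:=\frac{n-1}{n+3}. \tag{1.3}
$$

Since $\rho<1$, this includes every short-range metric. Assume also that $\mu$ is smooth and that, for some $\beta>1$,

$$
|\mu^{(i)}(t)|\le C(1+t)^{-\beta-i},\qquad i=0,1,2. \tag{1.4}
$$

There is no sign or size condition on $\mu$.

Let $\dot H^1$ be the completion of $C_c^\infty(M)$ in the norm $\|\nabla f\|_{L^2}$. Define $\dot H^s$, $|s|\le1$, by duality and interpolation, and write $\|\cdot\|_s$ for its norm. A *solution* on $[0,T]$ is a weak solution with bounded support that lies in $C\dot H^{1/2}\cap C^1\dot H^{-1/2}\cap L^{p+1}([0,T]\times M)$.

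**Theorem 1.** *Let $n\ge4$ and $p_S(n)<p\le\frac{n+3}{n-1}$, and assume (1.2)–(1.4). Suppose that either*

*(a) $M=\mathbb R^n$ and $g$ is nontrapping, or*

*(b) $g$ is Euclidean and $\mathcal K$ is strictly convex, with positive principal curvatures.*

*Then for all $u_0,u_1\in C_c^\infty(M)$ there is $\varepsilon_0>0$ such that (1.1) has a unique global solution for $0<\varepsilon<\varepsilon_0$. More generally, (a) and (b) may be replaced by the linear estimates (LE) and (St) of Section 2.1.*

The range of $p$ and the class of nonlinearities are those of [GLS]. The threshold is sharp: blow-up for $p<p_S(n)$ is proved outside obstacles in [ZH] and with scattering damping in [LT]. For blow-up with variable coefficients, including the critical power, see [WaY, LW2]. For $n=4$ the theorem is new for nonradial long-range metrics.

We do not treat metrics that decay more slowly than (1.3), although [MW, LW1] allow this for the radial part when $n=3,4$. For nonconvex obstacles our result is conditional on (LE) and (St).

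### Method

The low-dimensional proofs use Sobolev embedding on spheres. For large $n$ this needs more derivatives than $|u|^p$ has, since $p_S(n)\approx1+4/n$. The proofs in [GLS, T] use pointwise bounds for the wave kernel, which are unavailable when $g$ has conjugate points.

We prove a substitute for the estimate of [GLS], Theorem 3 below. In it the source is differentiated only once, along $\partial_t$ and along Morawetz's conformal vector field $K$, and the differentiated terms are allowed to grow. There are three ingredients.

1. In geodesic coordinates at infinity, the errors made by commuting with $K$ and by replacing $g$ with the flat metric contain only angular derivatives.
2. These errors are controlled by $Ku$ through two elliptic equations, one on the cones $r/t=\text{const}$ and one on time slices. Combining vector fields with elliptic estimates is in the spirit of [KS, MTT].
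3. The error created at time $D$ is small enough to be handled by unweighted estimates up to time $D^{1+\rho}$. After that time we propagate the weighted bound along the flow of $K$.

## 2. Preliminaries

### 2.1. Quoted estimates

Put $q_0=\frac{2(n+1)}{n-1}$. For Dirichlet solutions of $v_{tt}=\Delta_gv$ we use

$$
\|\langle x\rangle^{-1/2}\nabla_{t,x}v\|_{L^2([0,T]\times M)}\le C_\nu T^\nu\|\nabla_{t,x}v(0)\|_{L^2}\qquad(T\ge1,\ \nu>0), \tag{LE}
$$

$$
\|v\|_{L^{q_0}(\mathbb R\times M)}\lesssim\|v(0)\|_{1/2}+\|v_t(0)\|_{-1/2}. \tag{St}
$$

In case (a) these are contained in [SW, Theorems 1.2 and 1.4], which build on [BH, MT]. In case (b), (LE) is in [MS], and (St) is in [SS1, SS2, B, M].

We also use [GLS, Theorem 1.2]. Let $\Box=\partial_t^2-\Delta$ on $\mathbb R^{1+n}$, let $\Box^{-1}$ be the forward solution operator, and let $G$ be supported in $|x|\le t-1$. Then

$$
\|(t^2-|x|^2)^{\gamma_1}\Box^{-1}G\|_{L^q}\lesssim\|(t^2-|x|^2)^{\gamma_2}G\|_{L^{q'}} \tag{GLS}
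$$

for $2\le q\le q_0$, $\gamma_1<\frac{n-1}2-\frac nq$ and $\gamma_2>\frac1q$.

### 2.2. Normal form

Let $S^m$ denote the smooth functions on $\overline M$ with $|\partial^\kappa c|\lesssim\langle x\rangle^{m-|\kappa|}$ for all $\kappa$. The following reduction is standard.

**Lemma 2.** *For large $R$ there is a diffeomorphism $y\mapsto X(y)$ of $\{|y|\ge R\}$, with $X(y)-y\in S^{1-\rho}$, such that in polar coordinates $y=r\omega$ we have $X^*g=dr^2+r^2h_r$. Here $h_r$ is a metric on the sphere, and $X^*g$ satisfies (1.3).*

*Proof.* Let $X(r,\theta)$, $r\ge R$, be the unit-speed geodesic that leaves $R\theta$ at $r=R$ along the outward $g$-normal to $\{|x|=R\}$. The Christoffel symbols lie in $S^{-1-\rho}$. A continuity argument therefore gives $|\dot X-\theta|+|X/r-\theta|\lesssim R^{-\rho}$.

Differentiate the geodesic equation in $\theta$. By induction and Gronwall's inequality, $\partial_\theta^\kappa\dot X$ and $r^{-1}\partial_\theta^\kappa X$ are bounded, and $\partial_\theta^\kappa\ddot X=O(r^{-1-\rho})$, uniformly in $R$. Hence $\omega(\theta)=\lim_{r\to\infty}\dot X$ is a map of the sphere that is $O(R^{-\rho})$-close to the identity in each $C^k$. It is thus a diffeomorphism.

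Use $\omega$ as the angular variable. Since $\rho<1$, integration gives $X=r\omega+O(r^{1-\rho})$, and the same bound for all derivatives of the error in $r\partial_r$ and $\omega$. So $dX$ is $O(R^{-\rho})$-close to the identity as a function of $y=r\omega$, and $X$ is an injective local diffeomorphism. It is proper and maps the boundary sphere onto itself, so it is onto. Gauss's lemma gives the form of the metric. ∎

On the *end* $\{r\ge R\}$ we now write $x=r\omega$. Extend $r$ smoothly so that $1\le r<R$ on the rest of $\overline M$. Let $\Omega$ denote the rotation fields and $\Delta_\omega$ the Laplacian of the round sphere.

Choose a positive smooth $J$ such that the measure $J^{-2}d\mathrm{vol}_g$ equals $dx$ on the end. We use this measure from now on. The Dirichlet operator $H=-J\Delta_gJ^{-1}$ is self-adjoint. On the end, Lemma 2 gives

$$
H=-\Delta+\Theta,\qquad \Theta=r^{-2}\sum_{|\kappa|\le2}c_\kappa\Omega^\kappa,\qquad c_\kappa\in S^{-\rho}. \tag{2.1}
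$$

Put $P=\partial_t^2+H$. Waves for $P$ travel with speed at most one in $r$ on the end.

Let $\mathcal B$ be the class of operators $\sum_{|\kappa|\le2}c_\kappa r^{|\kappa|-2}\partial^\kappa$ with $c_\kappa\in S^0$, where $c_\kappa$ is supported in the end for $\kappa\ne0$. Call $L$ *tangential* if $L=cH+B$ with $c\in S^0$ and $B\in\mathcal B$, and if for $r\ge4R$ it has the form $r^{-2}\sum_{|\kappa|\le2}c_\kappa\Omega^\kappa$ with $c_\kappa\in S^0$.

Hardy's inequality, duality and interpolation give $\|f\|_s\approx\|H^{s/2}f\|_{L^2}$ and the following facts, which we use freely.

- Multiplication by $c$ is bounded on $\dot H^s$, with norm $\lesssim\sup(|c|+r|\nabla c|)$. If $c$ is supported in $r\ge2R$, it is also bounded between $\dot H^s(M)$ and $\dot H^s(\mathbb R^n)$ in both directions.
- $\|r^{-1/2}f\|_0\lesssim\|f\|_{1/2}$ and $\|f\|_{-1/2}\lesssim\|r^{1/2}f\|_0$.
- The operators $r^{-1}$ and $c\,\partial_r$, with $c\in S^0$ supported in the end, map $\dot H^{1/2}$ to $\dot H^{-1/2}$.
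- For $B\in\mathcal B\cup\{H\}$ and $\xi\in\mathbb C$, the operator $r^{-\xi}Br^\xi$ maps $\dot H^1$ to $\dot H^{-1}$, with norm polynomial in $|\xi|$.

### 2.3. The conformal vector field

Fix a smooth nondecreasing $b(r)$ with $b=0$ for $r\le2R$ and $b=r^2$ for $r\ge3R$. Define

$$
A=-\tfrac14[H,b]-\tfrac12=\tfrac12b'\partial_r+\tfrac14\Delta b-\tfrac12,\qquad K=(t^2+b)\partial_t+2tA .
$$

Let $K_0=(t^2+b)\partial_t+tb'\partial_r$, so that $K-K_0$ is multiplication by a function that is $O(t)$. Near $\partial M$ we have $K=t^2\partial_t-t$, so $K$ preserves the boundary condition. For $r\ge3R$,

$$
K=(t^2+r^2)\partial_t+2tr\partial_r+(n-1)t .
$$

On Minkowski space, $K$ and $K_0$ denote this operator and its vector field part, with $r=|x|$. There $\Box K=(K+4t)\Box$. With $Z=t\partial_t+r\partial_r$, direct expansion gives

$$
Z^2+nZ+(n-1)+\Delta_\omega=\partial_tK-r^2\Box . \tag{2.2}
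$$

On $M$ we have $[P,K]=4t\partial_t^2+(2+4A+[H,b])\partial_t+2t[H,A]$. The middle term vanishes by the choice of $A$. Therefore

$$
PK=(K+4t)P+2t\,r^{-\rho}L_1,\qquad L_1=r^\rho([H,A]-2H). \tag{2.3}
$$

The operator $L_1$ is tangential, because $[H,A]-2H$ equals $-2H$ for $r<2R$ and equals $[\Theta,r\partial_r]-2\Theta$ for $r>3R$.

## 3. The linear estimate

Fix $2<q\le q_0$ and put

$$
\gamma=\frac{n-1}2-\frac nq,\qquad a=\frac{n+1}{2q}-\frac{n-1}4,\qquad j=\frac{n-1}2\Big(\frac12-\frac1q\Big).
$$

Then

$$
j=\gamma+a=\frac1q-a,\qquad 0\le a<\frac12,\qquad 0<j\le\frac1{q_0}=\frac{\rho}{1+\rho}<\min\Big(\rho,\frac12\Big). \tag{3.1}
$$

For $T\ge1$ let

$$
\mathcal C_T=\{T\le t\le2T,\ r\le t\},\qquad \sigma=t(1+t-r),\qquad m_T=(T/r)^{\rho/2}.
$$

On $\mathcal C_T$ we have $T\le\sigma\lesssim T^2$, and hence

$$
\sigma^a\le T^{-j}\sigma^{1/q}. \tag{3.2}
$$

In the following norms, time ranges over $[T,2T]$, and the $L^q$ and $L^{q'}$ norms are taken over $\mathcal C_T$. The infima are over decompositions $G=G_1+G_2$ with $G_2$ supported in $\mathcal C_T$.

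$$
\begin{aligned}
\|v\|_{\mathcal S_T}&=\|(v,v_t)\|_{L^\infty(\dot H^{1/2}\times\dot H^{-1/2})}+T^{-1/2}\|m_T(v,v_t)\|_{L^2(\dot H^{1/2}\times\dot H^{-1/2})}+\|\sigma^{-a}v\|_{L^q},\\
\|G\|_{\mathcal N_T}&=\inf\big\{T^{1/2}\|m_T^{-1}G_1\|_{L^2\dot H^{-1/2}}+\|\sigma^aG_2\|_{L^{q'}}\big\},\\
\|G\|_{\mathcal E_T}&=\inf\big\{T^{1/2+j}\|m_TG_1\|_{L^2\dot H^{-1/2}}+\|\sigma^{1/q}G_2\|_{L^{q'}}\big\},\\
\|u\|_{X_T}&=\|\sigma^\gamma u\|_{L^q}+T^{j-1}\big(\|Ku\|_{\mathcal S_T}+\|u_t\|_{\mathcal S_T}\big),\\
\|F\|_{Y_T}&=\|\sigma^{1/q}F\|_{L^{q'}}+T^{j-1}\big(\|\sigma^aKF\|_{L^{q'}}+\|\sigma^aF_t\|_{L^{q'}}\big).
\end{aligned}
$$

Let $W(t)$ be smooth with $|W|+t|W'|\lesssim t^{-1-\beta}$ for $t\ge1$, and put $P_W=P+W$. Inverses of wave operators always denote forward solution operators. Let $t_0=100R/\delta$, where $\delta\in(0,1/8)$ depends only on $M,g,q$ and is fixed in Step 4 of Section 4.

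**Theorem 3.** *Let $n\ge4$ and assume (1.3), (LE) and (St). Let $\alpha_0\ge0$ and $\nu>0$. For all $F$ supported in $\{t\ge t_0+1,\ r\le t-2\}$,*

$$
\sup_{T\ge1}T^{-\alpha_0-\nu}\|P_W^{-1}F\|_{X_T}\lesssim\sup_{T\ge1}T^{-\alpha_0}\|F\|_{Y_T}.
$$

We write $f\lessapprox h$ if $f\le C_\nu T^\nu h$ for every $\nu>0$. The proof of Theorem 3 uses three lemmas.

**Lemma 4.** *If $G$ is supported in $\{t\ge t_0,\ r\le t\}$, then*

$$
\|P_W^{-1}G\|_{\mathcal S_T}\lessapprox\sup_{1\le D\le T}\|G\|_{\mathcal N_D}.
$$

*In particular, this holds for $\Box$ on $\mathbb R^{1+n}$.*

*Proof.* We first estimate $v=e^{\pm it\sqrt H}f$. For $1\le U\le t$,

$$
\|h\|_{L^2(t-U\le r\le t)}^2\lesssim\min\big(\|h\|_0^2,\ U\|h\|_0\|h\|_1,\ t^2\|h\|_1^2\big).
$$

The middle bound follows from $\int_{r=s}|h|^2\le2\|h\|_0\|\partial_rh\|_{L^2(r\ge s)}$ if $U\le t/2$ and $t\ge2R$. Otherwise it follows from Hardy's inequality, as does the last bound.

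A spectral piece of $h$ with $\sqrt H\approx\lambda$ therefore has norm $\lesssim\min(\lambda^{-1/2},U^{1/2},t\lambda^{1/2})\|h\|_{1/2}$ on this shell. Summing over dyadic $\lambda$ and $U$ gives $\|\sigma^{-1/2}v\|_{L^2(\mathcal C_T)}\lessapprox\|f\|_{1/2}$. Since $\frac1q=\frac{1-2a}{q_0}+\frac{2a}2$, Hölder's inequality and (St) give

$$
\|\sigma^{-a}v\|_{L^q(\mathcal C_T)}\lessapprox\|f\|_{1/2}. \tag{3.3}
$$

Next we claim that

$$
\|r^{-\rho/2}v\|_{L^{2/\rho}([0,2T];\dot H^s)}\lessapprox\|f\|_s,\qquad |s|\le1. \tag{3.4}
$$

By (LE), energy conservation and Hölder's inequality, $r^{-\rho/2}\nabla_{t,x}(J^{-1}v)$ has $L^{2/\rho}L^2$ norm $\lessapprox\|f\|_1$. The time derivative gives the case $s=0$. The space derivatives give $s=1$, by the Hardy inequality $\|r^{-1-\rho/2}h\|_0\lesssim\|r^{-\rho/2}\nabla h\|_0$. The case $s=-1$ follows because $r^{-\rho/2}Hr^{\rho/2}$ maps $\dot H^1$ to $\dot H^{-1}$. Interpolation gives (3.4).

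Compose (3.3), (3.4) and conservation of the $\dot H^s$ norms with the duals of (3.3) and (3.4). The source time exponents are below $2$ and the solution time exponents are above $2$. As in [SS2], the Christ–Kiselev lemma [CK] therefore gives the retarded estimates. Hölder's inequality in time converts $L^{2/\rho}$ and its dual into the $L^2$ norms in $\mathcal S_T$ and $\mathcal N_D$. Summing over $O(\log 2T)$ dyadic intervals proves the lemma for $W=0$.

In general, $v=P_W^{-1}G$ satisfies $v=P^{-1}G-P^{-1}(Wv)$ and is supported in $r\le t$. Thus $\|Wv\|_{-1/2}\lesssim t^{-\beta}\|v\|_{1/2}$. Gronwall's inequality bounds $\|v(t)\|_{1/2}$, and hence $Wv$ in $L^1\dot H^{-1/2}$. Duhamel's formula and the homogeneous estimates finish the proof. ∎

**Lemma 5.** *For $B\in\mathcal B$ and $G$ with bounded support,*

$$
\|BH^{-1}G\|_{L^{q'}}+\|H^{-1}G\|_{L^q(r\le4R)}\lesssim\|G\|_{L^{q'}},
$$

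$$
\|r^{-\rho/2}BH^{-1}G\|_{-1/2}+\|H^{-1}G\|_{L^q(r\le4R)}\lesssim\|r^{-\rho/2}G\|_{-1/2}.
$$

*The constants are uniform over bounded families in $\mathcal B$.*

*Proof.* By density we may take $G\in C_c^\infty(M)$. In the original coordinates the kernel of $H^{-1}$ is $O(|x-y|^{2-n})$, by [LSW] and the maximum principle. This gives the first local $L^q$ bound, since $\frac1{q'}-\frac1q<\frac2n$.

Let $f=H^{-1}G$ and $1<s<\infty$. For $-n/s'<\theta<n/s-2$ we claim that

$$
\|r^{-\theta-2}f\|_{L^s}+\|r^{-\theta}Bf\|_{L^s}\lesssim\|r^{-\theta}G\|_{L^s}. \tag{3.5}
$$

Indeed, the norm of $r^{-\theta-2}H^{-1}r^\theta$ from $L^s(r\approx2^l)$ to $L^s(r\approx2^k)$ is $O(2^{-(k-l)(\theta+n/s')})$ for $k\ge l$. It is $O(2^{-(l-k)(n/s-2-\theta)})$ for $k\le l$. Schur's test bounds the first term in (3.5), and rescaled interior elliptic estimates on annuli bound the second. When $s=2$, Caccioppoli's inequality also bounds $r^{-\theta-1}\nabla f$ in $L^2(M)$. Taking $s=q'$ and $\theta=0$ completes the proof of the first assertion.

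For the second assertion take $s=2$ and $\theta=(\rho-1)/2$, which is admissible since $n\ge4$. Consider the analytic families

$$
r^{-\theta-\xi}BH^{-1}r^{\theta+\xi},\qquad \mathbf 1_{r\le4R}\,H^{-1}r^{\theta+\xi}.
$$

On $\operatorname{Re}\xi=0$ they map $L^2$ to $L^2$ and to $L^q$ respectively, by (3.5) and $H^1_{\rm loc}\subset L^q_{\rm loc}$. For $\operatorname{Re}\xi=1$, use the identity

$$
r^{-\theta-1}H^{-1}r^{\theta+1}G=f-r^{-\theta-1}H^{-1}[H,r^{\theta+1}]f .
$$

Here $\|r^{-\theta}[H,r^{\theta+1}]f\|_0\lesssim\|f\|_1\lesssim\|G\|_{-1}$. By (3.5) and the gradient bound, the left side has $\dot H^1$ norm $\lesssim\|G\|_{-1}$. So on $\operatorname{Re}\xi=1$ the families map $\dot H^{-1}$ to $\dot H^{-1}$ and to $L^q$, with polynomial growth in $\xi$. Interpolate at $\xi=1/2$. ∎

**Lemma 6.** *Let $z$ be smooth and supported in $\{t\ge t_0,\ \delta t/2\le r\le t\}$, and let $\Phi=(Z^2+nZ+n-1+\Delta_\omega)z$. Then*

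$$
\|Zz\|_{\mathcal E_T}+\sum_{|\kappa|\le2}\|\Omega^\kappa z\|_{\mathcal E_T}\lesssim\sum_{T'\in\{T/2,T,2T\}}\big(\|\Phi\|_{\mathcal E_{T'}}+\|z\|_{\mathcal E_{T'}}\big).
$$

*Proof.* We may assume $T\ge t_0/2$. On $\mathbb R_+\times\mathbb R^n$, let $\mathcal Y_1$ be the space with norm $T^{1/2+j}\|f\|_{L^2\dot H^{-1/2}}$. Let $\mathcal Y_2$ be the space of functions supported in $|x|\le t$, with norm

$$
\big\|\big(T+T^2(1-|x|/t)\big)^{1/q}f\big\|_{L^{q'}} .
$$

Where $t\approx T$ and $\delta t/2\le r\le t$, we have $m_T\approx1$ and the weight above is comparable to $\sigma^{1/q}$. Inserting a cutoff in $r/T$ shows that the norm of $\mathcal Y=\mathcal Y_1+\mathcal Y_2$ is equivalent to the $\mathcal E$ norms for functions supported there.

Rotations act isometrically on both spaces. The dilation $e^{sZ}$ acts on $\mathcal Y_i$ as $e^{-c_is}$ times an isometry, where $c_1=(n+2)/2$ and $c_2=(n+1)/q'$. Put $N=n+2$. The operator

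$$
Q=(N^2-Z^2-\Delta_\omega)^{-1}=\int_0^\infty e^{-N^2\lambda}e^{\lambda Z^2}e^{\lambda\Delta_\omega}\,d\lambda
$$

is a superposition of dilations and rotations, and has norm at most $(N^2-c_i^2)^{-1}$ on $\mathcal Y_i$.

Moreover, $Z^k\Omega^\kappa Q$ is bounded on both spaces for $k+|\kappa|\le2$, uniformly in $T$. On the Hilbert space $\mathcal Y_1$ this follows from the spectral theorem, since $Z+c_1$ is skew-adjoint and commutes with rotations. On $\mathcal Y_2$, fix $|x|/t$. Then $Z^2+\Delta_\omega$ is the Laplacian of the cylinder with coordinates $(\log t,\omega)$. Apply the local $L^{q'}$ elliptic estimate on unit pieces of the cylinder, sum, and integrate in $|x|/t$.

Let $\chi=\chi(t/T)$ be a smooth cutoff supported in $[T/2,4T]$. Then

$$
\chi z=Q\big(-\chi\Phi+Z(\chi_1z)+\chi_2z\big),
$$

with cutoffs $\chi_1,\chi_2$ of the same kind. Apply $Z$ and use $ZQZ=Z^2Q$. This bounds $\|Z(\chi z)\|_{\mathcal Y}$ by the right side of the lemma. The bound holds for every such cutoff, so it also holds for $Z(\chi_1z)$. Now take $\chi=1$ on $[T,2T]$ and apply $\Omega^\kappa$ to the same identity. ∎

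## 4. Proof of Theorem 3

In Steps 1–4 we take $W=0$. We assume that $F$ is smooth up to the boundary, is supported in $\{t\ge t_0,\ r\le t-1\}$, and satisfies $\|F\|_{Y_T}\le T^{\alpha_0}$. Then $u=P^{-1}F$ is smooth and is supported in the same set. All constants will be independent of $F$. By Lemma 4 and (3.2),

$$
\|u\|_{\mathcal S_T}\lessapprox T^{\alpha_0},\qquad \|u_t\|_{\mathcal S_T}\lessapprox T^{1-j+\alpha_0}. \tag{4.1}
$$

Let $\zeta$ and $\psi$ be smooth functions of $r/(\delta t)$ such that

- $\zeta=1$ for $r\le\delta t$ and $\zeta=0$ for $r\ge2\delta t$;
- $\psi=0$ for $r\le\delta t/2$ and $\psi=1$ for $r\ge\delta t$.

Put $z=\psi u$ and

$$
E(T)=\|H(\zeta u)\|_{\mathcal E_T}+T^{-2}\sum_{|\kappa|\le2}\|\Omega^\kappa z\|_{\mathcal E_T}.
$$

We show that $E$ grows at most polynomially, and then that any polynomial bound can be improved.

### Step 1. What $E$ controls

Take a decomposition $H(\zeta u)=G_1+G_2$. Multiply both terms by a cutoff in $r/t$ that equals one for $r\le t/4$ and vanishes for $r\ge t/2$. On its support $\sigma\approx T^2$. Apply Lemma 5 at each time and multiply by the cutoff again. For bounded families $B(t)$ in $\mathcal B$ this gives

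$$
\|B(t)(\zeta u)\|_{\mathcal E_T}\le C\|H(\zeta u)\|_{\mathcal E_T}, \tag{4.2}
$$

with $C$ independent of $\delta$. It also gives $\|u(t)\|_{L^q(r\le4R)}\le h_1(t)+h_2(t)$, where

$$
\|h_1\|_{L^2[T,2T]}\lesssim T^{-1/2-j}E(T),\qquad \|h_2\|_{L^{q'}[T,2T]}\lesssim T^{-2/q}E(T). \tag{4.3}
$$

If $L$ is tangential, then $Lu=L(\zeta u)+(1-\zeta)Lz$. Hence

$$
\|Lu\|_{\mathcal E_T}\lesssim E(T). \tag{4.4}
$$

Each term in $E(T)$ is the norm of an expression $(cH+B)u$, with $c$ and $B$ in bounded families. Apply Lemma 5 to $Hu=F-u_{tt}$ and use (4.1). To restore the support condition, multiply by a cutoff in $t-r$ that equals one for $t-r\ge1$ and vanishes for $t-r\le0$. Its multiplier norm on $\dot H^{-1/2}$ is $O(T)$. It follows that $E(T)\lesssim T^C$ for some $C$.

Now suppose that, for some $\alpha\ge\alpha_0$,

$$
E(T)\lessapprox T^\alpha, \tag{4.5}
$$

and set

$$
\alpha'=\max(\alpha_0,\alpha-\eta),\qquad \eta=\min(j,\tfrac12-j)>0 .
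$$

### Step 2. The bound for $Ku$

We have $m_T^{-1}r^{-\rho}=T^{-\rho}m_T$. Also $r^{-\rho}\sigma^{-j}\lesssim T^{-2j}$ on $\mathcal C_T$, as one sees by considering $r\le t/2$ and $r\ge t/2$ and using $j<\rho$. Therefore

$$
\|r^{-\rho}G\|_{\mathcal N_T}\lesssim T^{-2j}\|G\|_{\mathcal E_T}.
$$

By (2.3), (3.2) and (4.4), $\|PKu\|_{\mathcal N_T}\lessapprox T^{1-j+\alpha_0}+T^{1-2j+\alpha}$. Lemma 4 gives

$$
\|Ku\|_{\mathcal S_T}\lessapprox T^{1-j+\alpha'}. \tag{4.6}
$$

### Step 3. The weighted bound

We prove that

$$
\|\sigma^\gamma u\|_{L^q(\mathcal C_T)}\lessapprox T^\alpha. \tag{4.7}
$$

**The compact region.** Let $h(t)=\|u(t)\|_{L^q(r\le4R)}$. Differentiate $h^q$, substitute $u_t=(t^2+b)^{-1}(Ku-2tAu)$, and integrate by parts in $r$. The boundary term at $r=4R$ is nonpositive. So

$$
h'\le Ct^{-1}h+t^{-2}\|Ku(t)\|_{L^q(r\le4R)} .
$$

Consequently $h(t)\lesssim\int_{t-1}^t\big(h(s)+s^{-2}\|Ku(s)\|_{L^q(r\le4R)}\big)ds$. By Young's inequality, (4.3) and (4.6),

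$$
T^{2\gamma}\|h\|_{L^q[T,2T]}\lessapprox T^\alpha\big(T^{2\gamma-1/2-j}+T^{2\gamma-2/q}+T^{j-1}\big)\lesssim T^\alpha .
$$

The last inequality uses $\gamma\le j<1/2$ and $\gamma\le1/q$.

**Reduction to Minkowski space.** Let $\phi(r)$ be smooth, zero for $r\le3R$ and one for $r\ge4R$. Regard $\phi u$ as a function on $\mathbb R^{1+n}$. By (2.1),

$$
G:=\Box(\phi u)=\phi F+r^{-\rho}L_2u ,
$$

with $L_2$ tangential. Take a dyadic partition of unity $\chi_D=\chi(t/D)$, with $\chi_D$ supported in $[D,4D]$. Only $O(\log 2T)$ values $D\le2T$ contribute on $\mathcal C_T$. It therefore suffices to prove, uniformly for these $D$, that

$$
\|\sigma^\gamma w\|_{L^q(\mathcal C_T)}\lessapprox D^\alpha,\qquad w:=\Box^{-1}(\chi_DG). \tag{4.8}
$$

By (4.4) and (4.5), on $[D,4D]$ we can write $G=G_1+G_2$, with both terms supported in $2R\le|x|\le t$, and

$$
D^{1/2}\|m_D^{-1}G_1\|_{L^2\dot H^{-1/2}}\lessapprox D^{\alpha-j-\rho},\qquad \|\sigma^{1/q}G_2\|_{L^{q'}}\lessapprox D^\alpha . \tag{4.9}
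$$

Let $w_i=\Box^{-1}(\chi_DG_i)$. The function $w_2$ satisfies (4.8), by (GLS) with $t$ replaced by $t+1$.

**Far from the light cone.** Suppose $t-|x|\ge20D$. For $D\le s\le4D$ and $|y|\le5D$, the fundamental solution equals

$$
c_n\big((t-s)^2-|x-y|^2\big)^{-(n-1)/2},
$$

where $c_n=0$ for odd $n$. It is $O(\sigma^{-(n-1)/2})$, and its $y$-gradient is $O(D^{-1}\sigma^{-(n-1)/2})$, where $\sigma=\sigma(t,x)$. After multiplication by $m_D$ and a cutoff to $|y|\le5D$, its $\dot H^{1/2}_y$ norm is $O((D/\sigma)^{(n-1)/2})$. Thus

$$
|w_1|\lessapprox(D/\sigma)^{(n-1)/2}D^{\alpha-j-\rho}.
$$

The part of $\mathcal C_T$ where $1+t-r\approx U$ has measure $O(T^nU)$. For $U\gtrsim D$, it follows that the $L^q$ norm of $\sigma^\gamma w_1$ on this part of the region $t-|x|\ge20D$ is

$$
\lessapprox U^{-(n-1)/q}D^{(n-1)/2}D^{\alpha-j-\rho}.
$$

The sum over dyadic $U\gtrsim D$ is $\lessapprox D^{\alpha+j-\rho}\le D^\alpha$.

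**Near the cone, early times.** Let $T_*=60D^{1+\rho}$ and $T\le2T_*$. Where $t-|x|\le20D$ we have $\sigma^\gamma\lesssim(TD)^j\sigma^{-a}$. By Lemma 4 and (4.9), the $L^q$ norm of $\sigma^\gamma w_1$ on this part of $\mathcal C_T$ is

$$
\lessapprox(T_*D)^jD^{\alpha-j-\rho}\approx D^{\alpha+(1+\rho)j-\rho}\le D^\alpha,
$$

by (3.1). This proves (4.8) for $T\le2T_*$.

**Near the cone, late times.** We first show that

$$
\|\sigma^{-a}Kw\|_{L^q(\mathcal C_{T'})}\lessapprox D^{1-j+\alpha}\qquad(4D\le T'\le2T). \tag{4.10}
$$

Let $v=K(\phi u)=\phi Ku+2tr\phi'u$. Then $\Box Kw=\chi_D\Box v+(K_0\chi_D)G$. So for $t\ge4D$,

$$
Kw=\Box^{-1}\big[(K_0\chi_D)G-2\chi_D'v_t-\chi_D''v\big].
$$

We estimate the bracket in $\mathcal N_{D'}$ for $D'=D$ and $D'=2D$.

- The first term is $\lessapprox D^{1-j+\alpha}$ by (4.9) and (3.2), since $D^{-1}K_0\chi_D$ is bounded in $S^0$ on $r\lesssim D$.
- The contribution of $\phi Ku$ is $\lesssim\|Ku\|_{\mathcal S_{D'}}$, by the $L^\infty_t$ part of that norm.
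- The contribution of $2tr\phi'u$ has the form $c_1u_t+c_2u$, with $c_i$ bounded in $S^0$ and supported in $r\le4R$. It is $\lesssim D^{1-\rho}\|u\|_{\mathcal S_{D'}}$, by the $L^2_t$ part of that norm.

Now (4.1), (4.6) and Lemma 4 give (4.10).

Let $\tau=t^2-|x|^2$. The function $w$ is smooth and supported in $|x|\le t-1$, where $\tau\approx\sigma$. Put

$$
\Gamma=\{t\ge T_*,\ 0\le\tau\le60D|x|\}.
$$

This set contains $\{t\ge T_*,\ 0\le t-|x|\le20D\}$. On $\Gamma$ we have $|x|\approx t$ and $\sigma\lesssim tD$. Furthermore,

$$
K_0\tau=2t\tau,\qquad K_0|x|=2t|x|,\qquad \operatorname{div}_{t,x}K_0=2(n+1)t .
$$

So $K_0$ is tangent to the lateral boundary of $\Gamma$. Since $\gamma q=\frac{(n-1)q}2-n$, these formulas also give the exact identity

$$
\operatorname{div}_{t,x}\big(|x|^{-1}\tau^{\gamma q}|w|^qK_0\big)=q\,|x|^{-1}\tau^{\gamma q}|w|^{q-2}w\,Kw .
$$

Let $\Gamma_t$ be the slice of $\Gamma$ at time $t$, and define

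$$
y(t)^q=\int_{\Gamma_t}\frac{t^2+|x|^2}{|x|}\,\tau^{\gamma q}|w|^q\,dx .
$$

The divergence theorem and Hölder's inequality give

$$
|y'(t)|\lesssim t^{1/q-2}\|\sigma^\gamma Kw(t)\|_{L^q(\Gamma_t)} .
$$

For $T_*\le T'\le2T$, (4.10) and (3.1) therefore yield

$$
\int_{T'}^{2T'}|y'|\,dt\lessapprox T'^{-1}(T'D)^jD^{1-j+\alpha}\lesssim\Big(\frac{T_*}{T'}\Big)^{1-j}D^{\alpha+(1+\rho)j-\rho}\le\Big(\frac{T_*}{T'}\Big)^{1-j}D^\alpha .
$$

The average of $y^q$ over $[T',2T']$ is comparable to $\|\sigma^\gamma w\|_{L^q(\mathcal C_{T'}\cap\Gamma)}^q$. By the early-time bound, $y\lessapprox D^\alpha$ at some time in $[T_*,2T_*]$. Summing over dyadic $T'$ gives $y\lessapprox D^\alpha$ on $[2T_*,2T]$. This completes the proof of (4.8), and so of (4.7).

### Step 4. Improving the bound for $E$

We show that $E(T)\lessapprox T^{\alpha'}$.

By Hölder's inequality and (4.7), the $L^2$ norm of $u$ on the part of $\mathcal C_T$ where $1+t-r\approx U$ is

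$$
\lessapprox(TU)^{-\gamma}(T^nU)^{1/2-1/q}T^\alpha=T^{1/2}U^{1/2-2j}T^\alpha .
$$

Summing over dyadic $1\le U\lesssim T$, we get

$$
T^{-2}\|u\|_{\mathcal E_T}\lesssim T^{j-1}\|u\|_{L^2(\mathcal C_T)}\lessapprox T^{\alpha-\eta}. \tag{4.11}
$$

By (4.6), if the $c_i$ are bounded in $S^0$ and $c_1$ is supported in the end, then

$$
T^{-2}\|(c_0\partial_t+c_1\partial_r+c_2r^{-1})Ku\|_{\mathcal E_T}\lesssim T^{j-1}\|Ku\|_{\mathcal S_T}\lessapprox T^{\alpha'}. \tag{4.12}
$$

**The exterior.** The cutoff $\psi$ commutes with $Z$ and $\Omega$. By (2.1) and (2.2),

$$
(Z^2+nZ+n-1+\Delta_\omega)z=\psi\big(\partial_tKu-r^2F+r^2\Theta u\big).
$$

The operator $r^\rho\phi\Theta$ is tangential, so (4.4) gives $T^{-2}\|\psi r^2\Theta u\|_{\mathcal E_T}\lesssim T^{-\rho}E(T)$. Together with $\|F\|_{\mathcal E_T}\le T^{\alpha_0}$, (4.11) and (4.12), Lemma 6 yields

$$
T^{-2}\Big(\|Zz\|_{\mathcal E_T}+\sum_{|\kappa|\le2}\|\Omega^\kappa z\|_{\mathcal E_T}\Big)\lessapprox T^{\alpha'}. \tag{4.13}
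$$

**The interior.** Put $\tilde A=2t(t^2+b)^{-1}A$, so that $u_t=(t^2+b)^{-1}Ku-\tilde Au$. Differentiating in $t$ and substituting once more, we obtain

$$
u_{tt}=(\partial_t-\tilde A)\frac{Ku}{t^2+b}+\mathcal Lu,\qquad \mathcal L=\tilde A^2-[\partial_t,\tilde A].
$$

The operator $\mathcal L$ contains only radial derivatives. It has the form $(r/t)^2B(t)$, where $B(t)$ is a bounded family in $\mathcal B$ that does not depend on $\delta$. The equation $Pu=F$ gives

$$
H(\zeta u)=-\mathcal L(\zeta u)+\zeta F-\zeta(\partial_t-\tilde A)\frac{Ku}{t^2+b}+[H+\mathcal L,\zeta]u. \tag{4.14}
$$

Since $r/t\le2\delta$ on the support of $\zeta$, (4.2) gives

$$
\|\mathcal L(\zeta u)\|_{\mathcal E_T}\le C\delta^2\|H(\zeta u)\|_{\mathcal E_T},
$$

with $C$ independent of $\delta$. Fix $\delta$ so that $C\delta^2\le1/2$, and absorb this term. The second and third terms on the right of (4.14) have norm $\lessapprox T^{\alpha'}$, by the assumption on $F$ and (4.12).

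By (2.1), the commutator in (4.14) equals $t^{-2}(c\,r\partial_ru+c'u)$, where $c$ and $c'$ are bounded in $S^0$ and supported in $\delta t\le r\le2\delta t$. In that region $u=z$ and

$$
r\partial_ru=\frac{tKu-(t^2+r^2)Zz-(n-1)t^2u}{t^2-r^2}.
$$

By (4.11)–(4.13), the commutator also has norm $\lessapprox T^{\alpha'}$. Hence $E(T)\lessapprox T^{\alpha'}$.

Starting from the polynomial bound of Step 1, finitely many repetitions give (4.5) with $\alpha=\alpha_0$. Then (4.1), (4.6) and (4.7) give $\|u\|_{X_T}\lessapprox T^{\alpha_0}$.

### Step 5. The potential, and rough sources

Let $F$ be as before, and now let $u=P_W^{-1}F$. Lemma 4 bounds $\|u\|_{\mathcal S_T}$ polynomially in $T$. It also bounds $\|u_t\|_{\mathcal S_T}$ polynomially, since $P_Wu_t=F_t-W'u$. Pairing $Hu=F-Wu-u_{tt}$ with $u$ then bounds $\|\nabla u\|_{L^2(\mathcal C_T)}$ polynomially. Thus $\|Wu\|_{Y_T}\lesssim T^C$, and the case $W=0$ gives a polynomial bound for $\|u\|_{X_T}$.

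Since $1/q-\gamma=2a$ and $\|\sigma^{2a}\|_{L^{q/(q-2)}(\mathcal C_T)}\lesssim T^2$, Hölder's inequality and (3.2) give

$$
\|Wu\|_{Y_T}\lesssim T^{1-\beta}\|u\|_{X_T}.
$$

Each application of the case $W=0$ to $Pu=F-Wu$ therefore improves a growth exponent $\alpha$ to $\max(\alpha_0,\alpha+1-\beta)$. After finitely many steps we reach $\alpha_0$.

Finally, let $F$ be as in Theorem 3. To estimate $u$ on $[T,2T]$ we may, by causality, multiply $F$ by a cutoff $\theta(t/T)$ that equals one for $t\le3T$ and vanishes for $t\ge4T$. By (3.2), this increases the $Y$ norms by at most a constant factor. Extend $F$ by zero across $\partial M$, near which $K=t^2\partial_t-t$, and mollify. By Friedrichs' lemma, the mollified functions and their images under $\partial_t$ and $K$ converge in $L^{q'}$. They satisfy the support condition of Steps 1–4. Passing to the limit proves Theorem 3. ∎

## 5. Proof of Theorem 1

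Take $q=p+1\in(2,q_0]$, so that $pq'=q$. The assumption $p>p_S(n)$ says precisely that

$$
d:=p\gamma-\frac1q=(p-1)\gamma-2a=\frac{(n-1)p^2-(n+1)p-2}{2(p+1)}>0 .
$$

**Reduction.** Translate time so that the data are given at a time $t_1\ge t_0+2$ and are supported in $r\le t_1-4$. Translate $\mu$ accordingly. Replace $u$ by $\Lambda u$, where

$$
\Lambda=J\exp\Big(\tfrac12\int_{t_1}^t\mu\Big).
$$

The equation becomes

$$
P_Wu=\mathcal F(u),\qquad W=-\tfrac12\mu'-\tfrac14\mu^2,\qquad \mathcal F(u)=\Lambda F_p(u/\Lambda).
$$

Extend $W$ smoothly to earlier times. By (1.4), it satisfies the assumption of Section 3. On $r\le t$ we have $\Lambda\approx1$ and $|\partial_t\Lambda|+t^{-1}|K_0\Lambda|\lesssim1$.

**The nonlinear estimates.** If $u$, $u_t$ and $Ku$ are locally in $L^q$, the chain rule gives

$$
|K\mathcal F(u)|+|\partial_t\mathcal F(u)|\lesssim|u|^{p-1}\big(|Ku|+|u_t|\big)+t|u|^p .
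$$

Since $\sigma\ge T$ on $\mathcal C_T$, Hölder's inequality gives there

$$
\begin{aligned}
\|\sigma^{1/q}|u|^p\|_{L^{q'}}&\le T^{-d}\|\sigma^\gamma u\|_{L^q}^p,\\
\|\sigma^a|u|^{p-1}v\|_{L^{q'}}&\le T^{-d}\|\sigma^\gamma u\|_{L^q}^{p-1}\|\sigma^{-a}v\|_{L^q}.
\end{aligned} \tag{5.1}
$$

Using (3.2) for the term $t|u|^p$, we conclude that on $t\ge t_1$,

$$
\|\mathcal F(u)\|_{Y_T}\lesssim T^{-d}\|u\|_{X_T}^p. \tag{5.2}
$$

**The iteration.** We set it up so that the source has no jump at $t_1$. Let $f_0\in C_c^1(M)$ be the value of $\mathcal F(u)$ at $t=t_1$, which is determined by the data. Let $f=\theta_1(t)f_0$, where $\theta_1\in C_c^\infty$ and $\theta_1(t_1)=1$.

Let $u_L$ solve $P_Wu_L=f$ with the given data at $t_1$. Put $u^{(0)}=\theta_2(t)u_L$, where $\theta_2$ is smooth, vanishes for $t\le t_1-1$ and equals one for $t\ge t_1$. By energy estimates, $P_Wu^{(0)}$ is compactly supported and has space-time $H^1$ norm $O(\varepsilon)$. It also satisfies the support condition of Theorem 3.

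Put $\nu=d/p$ and $\|u\|_X=\sup_TT^{-\nu}\|u\|_{X_T}$. Theorem 3 gives $\|u^{(0)}\|_X\lesssim\varepsilon$. Define

$$
u^{(k+1)}=u^{(0)}+P_W^{-1}\Big[\mathbf 1_{t\ge t_1}\big(\mathcal F(u^{(k)})-f\big)\Big].
$$

Every iterate has the prescribed data at $t_1$, so $\mathcal F(u^{(k)})-f$ has zero trace there. Applying $\partial_t$ or $K$ to the bracket therefore produces no boundary term. Theorem 3 with $\alpha_0=0$, together with (5.2), gives

$$
\|u^{(k+1)}\|_X\le C\varepsilon+C\|u^{(k)}\|_X^p .
$$

For small $\varepsilon$ it follows that $\|u^{(k)}\|_X\le2C\varepsilon$ for all $k$. Lemma 4 and (5.1) then give

$$
\sup_TT^{-\nu}\|u^{(k+1)}-u^{(k)}\|_{\mathcal S_T}\le C'\varepsilon^{p-1}\sup_TT^{-\nu}\|u^{(k)}-u^{(k-1)}\|_{\mathcal S_T}.
$$

For small $\varepsilon$, the iterates therefore converge in $C\dot H^{1/2}\cap C^1\dot H^{-1/2}\cap L^q$ on bounded time intervals, and the nonlinear terms converge in $L^{q'}$. The limit is a global solution on $t\ge t_1$.

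**Uniqueness.** Let $u$ and $v$ be solutions on a bounded time interval that agree up to time $s$. After a time translation, their supports lie in $r\le t$. Lemma 4 gives, with norms taken over $[s,s+h]\times M$,

$$
\|u-v\|_{L^q}\le C\big(\|u\|_{L^q}+\|v\|_{L^q}\big)^{p-1}\|u-v\|_{L^q}.
$$

The constant does not depend on $h$. For small $h$ this forces $u=v$ on $[s,s+h]$, and uniqueness follows by continuation. ∎
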